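\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand\step[2]{\medskip\noindent{\bf Step #1:} {\it #2}\par\smallskip}
\newcommand\new[1]{{\bf #1}}
\newcommand\eps{\epsilon}
\newcommand\NN{{\mathbb N}}
\newcommand\RR{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\htop{h_{\operatorname{top}}}
\newcommand\id{\operatorname{id}}
\newcommand\diag{\operatorname{diag}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[The Regularity Threshold for Horseshoes]{The Regularity Threshold for Horseshoes, and Maximal Entropy Measures below It}
\author{Claude}
\date{Autonomous unpublished manuscript}


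\begin{abstract}
We determine the exact regularity needed for Katok's horseshoe theorem. Consider the diffeomorphisms whose derivative has modulus of continuity $r^{\beta(r)}$, and let $E_n$ be the tower of $n$ exponentials. If $\sum_n\beta(1/E_n)$ diverges, then every hyperbolic ergodic measure, in any dimension, is approximated in entropy by horseshoes. This condition is strictly weaker than H\"older continuity. If the series converges, then the class contains a minimal, area-preserving diffeomorphism of the two-torus with positive entropy and uncountably many ergodic measures of maximal entropy. In particular, Sarig's countability theorem does not extend to $C^1$ surface diffeomorphisms.
\end{abstract}

\keywords{Topological entropy; measures of maximal entropy; horseshoes; Pesin theory; modulus of continuity; approximation by conjugation.}

\maketitle

\section{Introduction}

On a surface, positive topological entropy forces a rich hyperbolic structure, provided the map is smooth enough. A.~Katok \cite{Katok,KH} proved that the entropy of a $C^{1+\alpha}$ surface diffeomorphism is approximated by horseshoes. When the entropy is positive, this gives the \new{logarithmic lower bound}
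\begin{equation}\label{eq:log}
 \limsup_{n\to\infty}\frac1n\log\#\{x:f^nx=x\}\geq \htop(f).
\end{equation}
J.~Buzzi \cite{Buzzi} conjectured that such a diffeomorphism has at most countably many ergodic measures of maximal entropy, and finitely many if it is $C^\infty$. He proved finiteness for the model class of piecewise affine homeomorphisms. The two conjectures were settled by Sarig \cite{Sarig} and by Buzzi, Crovisier and Sarig \cite{BCS}. Recently Lin and Tian \cite{LT} showed that a transitive $C^{1+\alpha}$ surface diffeomorphism with positive entropy has at most one such measure.

All these results on diffeomorphisms rest on Pesin theory, and hence on the H\"older continuity of the derivative. Without it, Pesin's stable manifold theorem fails in higher dimensions \cite{Pugh,BCSh}, though horseshoes can be recovered from a dominated splitting \cite{Gelfert}. At the other extreme, M.~Rees \cite{Rees} built a minimal homeomorphism of $\TT^2$ with positive entropy. Following a question of Herman \cite[p.~141]{Katok}, B\'eguin, Crovisier and Le Roux \cite[Sec.~1.2]{BCL} asked for the best possible regularity of such an example.

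We locate the exact boundary between the theorem of Katok and the phenomenon of Rees. It lies strictly between $C^1$ and the H\"older classes. We also show that, below this boundary, the countability of the measures of maximal entropy breaks down.

\subsection{Definitions and Statements}

\begin{definition}
An \new{admissible modulus} is a non-decreasing function $\omega:(0,r_0]\to(0,1)$, with $r_0<1$ and $\omega(0^+)=0$, whose \new{exponent}
$$\beta(r):=\frac{\log\omega(r)}{\log r}$$
is non-decreasing and at most $1$. A $C^1$ diffeomorphism $f$ of a closed manifold is of \new{class $C^{1,\omega}$} if, in a finite atlas, $\|Df(x)-Df(y)\|\leq \text{const}\cdot\omega(|x-y|)$ for all nearby $x,y$.
\end{definition}

Thus $Df$ is H\"older with exponent $\beta(r)$ at the scales above $r$, and this exponent may deteriorate as $r\to0$. We measure the deterioration along the \new{tower of exponentials}
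$$E_0:=1,\qquad E_{n+1}:=\exp E_n.$$

An ergodic measure is \new{hyperbolic} if it has no zero Lyapunov exponent. A \new{horseshoe} is a compact hyperbolic set of some iterate $f^\ell$, on which $f^\ell$ is topologically conjugate to a full shift. If the shift has $N$ symbols, the entropy of the horseshoe is $\frac1\ell\log N$. As in \cite{Buzzi}, a \new{maximum measure} is an ergodic invariant probability measure $\mu$ with $h(f,\mu)=\htop(f)$.

Our main result, whose proof is completed in Sec.~\ref{sec:main}, is the following.

\begin{theorem}\label{thm:threshold}
Let $\omega$ be an admissible modulus with exponent $\beta$. The following assertions are equivalent.
\begin{enumerate}[(i)]
\item $\sum_n\beta(1/E_n)=\infty$, the sum being over all large $n$.
\item For every $C^{1,\omega}$ diffeomorphism $f$ of a closed manifold, every hyperbolic ergodic measure $\mu$ and every $\eps>0$, there is a horseshoe with entropy at least $h(f,\mu)-\eps$.
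\item Every $C^{1,\omega}$ diffeomorphism of a closed surface with positive entropy satisfies \eqref{eq:log}.
\item Every minimal $C^{1,\omega}$ diffeomorphism of $\TT^2$ has zero entropy.
\item The topological entropy is lower semicontinuous, for the $C^1$ topology, at every $C^{1,\omega}$ diffeomorphism of a closed surface.
\end{enumerate}
\end{theorem}

For instance, define the iterated logarithm by $\log^*=\log$ on $[1,e]$ and $\log^*(e^u)=1+\log^*u$ for $u\geq1$, so that $\log^*E_n=n$. For $s>0$ the modulus
$$\omega(r)=r^{1/(\log^*(1/r))^s}$$
is admissible near $0$ and weaker than every H\"older modulus. Katok's theorem holds in this class if and only if $s\leq1$.

The necessity of (i) comes from a more precise result.

\begin{theorem}\label{thm:example}
Let $\omega$ be an admissible modulus with $\sum_n\beta(1/E_n)<\infty$. There is an area-preserving $C^{1,\omega}$ diffeomorphism $f$ of $\TT^2$ such that:
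\begin{enumerate}
\item $\htop(f)>0$ and $f$ has uncountably many maximum measures;
\item $f$ is minimal;
\item $f$ is a $C^1$ limit of $C^\infty$ conjugates of a translation.
\end{enumerate}
\end{theorem}

Hence the countability in Conjecture~1 of \cite{Buzzi} is false in class $C^1$. It remains false if the derivative is Dini continuous, or has modulus $\exp(-|\log r|^\gamma)$ with $\gamma<1$. Theorem~\ref{thm:example} also settles the case $r=1$ of \cite[Question~1]{BCS}, which asks whether a transitive $C^r$ surface diffeomorphism with positive entropy can have several maximum measures. The answer is yes, whereas it is no for every $r>1$ by \cite{LT}.

\subsection{Outline of the Proof}

Section~\ref{sec:horse} treats the divergent case. Without H\"older continuity, we cannot make the size of the Pesin charts vary slowly along a whole orbit. But Katok's argument only needs slow variation until the orbit returns very close to its starting point. The waiting time is about the exponential of the hyperbolicity parameters of that point. A given measure puts summable masses on the successive ranges $(E_n,E_{n+4}]$ of these parameters. If the exponents are not summable, some range has mass much smaller than the corresponding exponent, and we work in that range.

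Sections~\ref{sec:towers} to~\ref{sec:entropy} treat the convergent case. We conjugate a translation along nested Rokhlin towers. In the tower of level $n$, an orbit follows a horseshoe and then retraces its steps. At the turning time, very thin strips have become round, so a tiny shear there has a large effect. These shears create the horseshoe that is followed, and retraced, by the tower of level $n+1$. Retracing would normally halve the entropy at each level. We prevent this by shifting the scale on the way back, so that the digits displayed on the return trip are those that were hidden on the way out.

Section~\ref{sec:limit} proves that the limit is $C^{1,\omega}$ and minimal. Section~\ref{sec:entropy} computes its entropy exactly, using a zero-one law for the invariant measures. The towers split in two at each level, and each branch of the resulting binary tree carries a measure of maximal entropy.

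\subsection{Some Comments}

Section~\ref{sec:horse} follows the scheme of Katok and Mendoza \cite[Supplement]{KH}; the new ingredient is Lemma~\ref{lem:window}. Closing lemmas that use only a finite piece of orbit are due to Climenhaga and Pesin \cite{CP}, to Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ}, and to Fayad and Zhang \cite{FZ}. The closest earlier result is the growth gap of \cite{AFLXZ} for conservative $C^2$ surface diffeomorphisms, where a tower of exponentials already governs the time scales.

Our construction uses approximation by conjugation \cite{AK}, with conjugacies supported in Rokhlin towers as in \cite{Rees,BCL}. That a small perturbation can exchange expansion and contraction in the absence of domination is the mechanism of Ma\~n\'e and Bochi \cite{Bochi}. Minimality is obtained by adding large coboundaries, as in Furstenberg's skew products \cite{Furstenberg}.

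Two questions remain open here. We do not know whether Sarig's theorem holds for the non-H\"older moduli satisfying (i). Also, our examples are far from uniquely ergodic, and we do not address the strictly ergodic version of the question in \cite{BCL}.

\section{Horseshoes in the Divergent Case}\label{sec:horse}

In this section $\sum_n\beta(1/E_n)=\infty$, $f$ is a $C^{1,\omega}$ diffeomorphism of a closed $d$-dimensional manifold $M$, and $\mu$ is a hyperbolic ergodic measure.

\subsection{Lyapunov Coordinates}

Fix a finite atlas. Assign to each $x\in M$, in a Borel way, a chart containing a ball of fixed radius about $x$. We use this chart to identify $T_xM$ with the Euclidean space $\RR^d$ and to write $x+v$ for small $v$. The next lemma is classical (see \cite[Supplement]{KH} and \cite{Sarig}) and only uses that $f$ is $C^1$.

\begin{lemma}\label{lem:lyap}
There are $\chi\in(0,1)$, $K<\infty$ and measurable matrices $C(x)\in GL(d,\RR)$ such that, almost everywhere:
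\begin{enumerate}
\item $\|C(x)\|\leq1$;
\item $A(x):=C(fx)^{-1}Df(x)C(x)$ has the block form $\diag(A^s,A^u)$, with $\|A^s\|$, $\|(A^u)^{-1}\|\leq e^{-\chi}$ and $\|A(x)^{\pm1}\|\leq K$;
\item $a(x):=\log\|C(x)^{-1}\|$ satisfies $|a(fx)-a(x)|\leq K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\chi$ smaller than the absolute values of all the exponents. Write $v=v^s+v^u$ in the Oseledets splitting $E^s\oplus E^u$ and set
$$|v|_x^2:=2\sum_{j\geq0}e^{2\chi j}\left(|Df^jv^s|^2+|Df^{-j}v^u|^2\right)\geq|v|^2.$$
Let $C(x)$ be an isometry from $\RR^d$ to $(T_xM,|\cdot|_x)$ sending two complementary coordinate subspaces to $E^s$ and $E^u$. This gives (1). For $v\in E^s$ we have $|v|_x^2=2|v|^2+e^{2\chi}|Dfv|_{fx}^2$, hence
$$e^\chi|Dfv|_{fx}\leq|v|_x\leq\text{const}\cdot|Dfv|_{fx}.$$
Together with the symmetric estimate on $E^u$, this gives (2). Finally, (3) follows from $C(fx)^{-1}=A(x)C(x)^{-1}Df(x)^{-1}$, after increasing $K$.
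\end{proof}

\subsection{Estimates on Finite Windows}

Put $\beta_n:=\beta(1/E_{n+5})$. As $\beta$ is non-decreasing,
\begin{equation}\label{eq:holder}
 \omega(r)\leq r^{\beta_n}\qquad\text{for } 1/E_{n+5}\leq r\leq r_0.
\end{equation}

\begin{lemma}\label{lem:window}
There are infinitely many $n$ such that $\beta_n\geq n^{-2}$ and the set
$$X_n:=\left\{x:\ a(f^jx)\leq E_n+\tfrac\chi2\beta_n|j|\ \text{ for all }|j|\leq E_{n+3}\right\}$$
has measure at least $1/2$.
\end{lemma}

\begin{proof}
Let $Y_n:=\{E_n<a\leq E_{n+4}\}$. Then $\sum_n\mu(Y_n)\leq4$, whereas $\sum_n\beta_n=\infty$. So there is a sequence of integers $n\to\infty$ along which
\begin{equation}\label{eq:goodn}
 \frac{\mu(Y_n)+n^{-2}}{\beta_n}\longrightarrow0.
\end{equation}
Let $n$ be large, $a(x)\leq E_n$ and $0<j\leq E_{n+3}$. For $0\leq i\leq j$ we have $a(f^ix)\leq E_n+KE_{n+3}\leq E_{n+4}$. Let $j_0\leq j$ be the last time at which $a(f^{j_0}x)\leq E_n$. Then $f^ix\in Y_n$ for $j_0<i\leq j$, and therefore
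$$a(f^jx)\leq E_n+K\cdot\#\{0<i\leq j:f^ix\in Y_n\}.$$
The same holds in the past. The maximal ergodic inequality, applied to $1_{Y_n}$ for $f$ and for $f^{-1}$, gives
$$\mu(M\setminus X_n)\leq\mu\{a>E_n\}+\frac{4K\mu(Y_n)}{\chi\beta_n}.$$
The right hand side tends to zero along the sequence \eqref{eq:goodn}.
\end{proof}

\subsection{Concatenation of Returns}

\begin{proposition}\label{prop:horse}
For every $\eps>0$, $f$ has a horseshoe with entropy at least $h(f,\mu)-\eps$.
\end{proposition}

\begin{proof}
Write $h=h(f,\mu)$, and let $B_\ell(x,\rho)$ be the set of points whose orbit stays $\rho$-close to that of $x$ at the times $0,\dots,\ell-1$. The Brin--Katok theorem \cite{BK} states that
$$\lim_{\rho\to0}\liminf_{\ell\to\infty}-\frac1\ell\log\mu(B_\ell(x,\rho))=h\quad\text{almost everywhere}.$$
So there are $\rho>0$, $\ell_0$ and a set $X$ with $\mu(X)\geq9/10$ such that
\begin{equation}\label{eq:BK}
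 \mu(B_\ell(x,\rho))\leq e^{-\ell(h-\eps/2)}\qquad(x\in X,\ \ell\geq\ell_0).
\end{equation}
We take $n$ as in Lemma~\ref{lem:window} and large. All asymptotic statements refer to $n\to\infty$.

\step1{Many close returns}

Partition $X_n$ into $J$ pieces, on each of which the chart is constant and $(x,C(x))$ varies by at most $1/E_{n+2}$. We can do this with $J\leq E_{n+2}^{d^2+d+1}$. Let $p:=\lceil E_{n+2}\rceil$. Then $\log J=o(p)$ and $10Jp\leq E_{n+3}$.

In a given piece, consider the points that return to it at none of the times $p,2p,\dots,10Jp$. This set has $10J$ disjoint iterates, so its measure is at most $1/(10J)$. Hence the points of $X\cap X_n$ that return to their own piece at one of these times have measure at least $3/10$. So there are a piece $P$ and a time $\ell\in[p,E_{n+3}]$ with
$$\mu(X\cap P\cap f^{-\ell}P)\geq\frac{3}{100J^2}\geq e^{-\eps\ell/2}.$$
Let $S$ be a maximal $(\ell,\rho)$-separated subset of $X\cap P\cap f^{-\ell}P$. By \eqref{eq:BK}, $\#S\geq e^{\ell(h-\eps)}$.

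\step2{Charts along the concatenations}

Given $(x_k)\in S^\ZZ$, set $z_{k\ell+j}:=f^jx_k$ for $0\leq j<\ell$. Both $x_k$ and $f^\ell x_k$ belong to $X_n$, so
$$a(z_i)\leq E_n+\tfrac\chi2\beta_n\dist(i,\ell\ZZ).$$
Define the sizes
$$Q_i:=\exp\left(-2E_n/\beta_n-\tfrac\chi2\dist(i,\ell\ZZ)\right).$$
Since $n^{-2}\leq\beta_n\leq1$ and $\ell\leq E_{n+3}$, we have $1/E_{n+5}\leq Q_i\leq e^{-2E_n}$. Thus \eqref{eq:holder} applies and yields
\begin{equation}\label{eq:nonlin}
 e^{a(z_{i+1})}\omega(Q_i)\leq e^{a(z_{i+1})}Q_i^{\beta_n}\leq e^{1-E_n}.
\end{equation}
Let $\Psi_i(v):=z_i+Q_iC(z_i)v$, and let $F_i:=\Psi_{i+1}^{-1}\circ f\circ\Psi_i$ on the unit ball. The matrices $A_i:=(Q_i/Q_{i+1})A(z_i)$ are block diagonal and hyperbolic with rate $e^{-\chi/2}$. We have
\begin{align*}
 \|DF_i-A_i\|&\leq\text{const}\cdot e^{a(z_{i+1})}\left(\omega(Q_i)+\|C(fz_i)-C(z_{i+1})\|\right),\\
 |F_i(0)|&\leq e^{a(z_{i+1})}|fz_i-z_{i+1}|/Q_{i+1}.
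\end{align*}
If $\ell$ does not divide $i+1$, then $fz_i=z_{i+1}$. Otherwise both points lie in $P$, and the terms involving their difference are $O(e^{E_n+2n^2E_n}/E_{n+2})$. With \eqref{eq:nonlin}, this shows that $\|DF_i-A_i\|$ and $|F_i(0)|$ tend to zero uniformly.

\step3{Conclusion}

Lemma~\ref{lem:shadow} gives a unique point $\pi((x_k))$ whose $i$-th iterate lies in the $\Psi_i$-image of the unit ball for every $i\in\ZZ$. By uniqueness, $\pi$ intertwines the shift with $f^\ell$. It also has a closed graph, so it is continuous. It is injective because $S$ is $(\ell,\rho)$-separated and the $Q_i$ are much smaller than $\rho$. Only finitely many charts $\Psi_i$ occur, so the last assertion of Lemma~\ref{lem:shadow} shows that $\pi(S^\ZZ)$ is a hyperbolic set.
\end{proof}

\section{Construction of the Towers}\label{sec:towers}

From here to the end of Sec.~\ref{sec:entropy} we assume that $\sum_n\beta(1/E_n)<\infty$. The notation of Sec.~\ref{sec:horse} is no longer in use.

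\subsection{Parameters}

Let $\theta:=1/32$. For a large $n_0\geq3$ we can choose negative powers of two $\eps_n\leq1/16$, $n\geq0$, such that
\begin{equation}\label{eq:eps}
 \sum_n\eps_n<\infty,\qquad \eps_n\geq12\,\beta(1/E_{n+n_0}),\qquad\eps_n\geq(n+n_0)^{-2}.
\end{equation}
Let $k_0$ be a power of two with $\eps_0k_0\geq E_{n_0}$, and define inductively
$$d_n:=\eps_nk_n,\qquad\delta_n:=\theta^{d_n},\qquad k_{n+1}:=\frac{k_n}{\delta_n},\qquad L_n:=\frac{\eps_{n+1}}{\delta_n}=\frac{d_{n+1}}{k_n}.$$
If $d_n\geq E_{n+n_0}$, then $L_n\geq(n+n_0+1)^{-2}32^{d_n}>16\exp d_n$. By induction,
\begin{equation}\label{eq:growth}
 d_n\geq E_{n+n_0}\quad\text{and}\quad L_n>16\exp d_n\qquad(n\geq0).
\end{equation}
The integers $k_n,d_n,L_n$ are powers of two, and $k_n$ divides $d_{n+1}$. We also set
\begin{gather*}
 \ell_n:=\frac{k_n}2+d_n,\qquad m_n:=\frac{\ell_{n+1}}{k_n}=\frac1{2\delta_n}+L_n,\qquad\gamma_n:=\frac{\eps_{n+1}}2,\\
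 J_n:=2m_n+4L_n=\frac{1+6\eps_{n+1}}{\delta_n},\qquad a_n:=J_n+2L_n=\frac{1+8\eps_{n+1}}{\delta_n}.
\end{gather*}
Note that $J_n/a_n\leq1-2\gamma_n$. The \new{offsets} are $c_0:=1$ and $c_n:=k_{n-1}/2$; they satisfy $c_n\leq d_n$. Finally, let
$$\zeta_n:=(1-\theta^{k_n})^2,\qquad\lambda_0:=1/2,\qquad\lambda_{n+1}:=\zeta_n\delta_n^3.$$

Let $\alpha$ have the continued fraction expansion $[0;3,a_0,a_1,\dots]$. We index its convergents $p_n/q_n$ so that $q_{-1}=1$, $q_0=3$ and $q_{n+1}=a_nq_n+q_{n-1}$. Put $\alpha_n:=q_n\alpha-p_n$ and $r_n:=|\alpha_{n-1}|$. Recall that $r_n=a_nr_{n+1}+r_{n+2}$, and that the points $t\alpha$, $0\leq t<q_n$, cut the circle into arcs with lengths between $r_n$ and $2r_n$. In particular
\begin{equation}\label{eq:r}
 \delta_n/2\leq r_{n+1}/r_n\leq1/a_n\leq\delta_n.
\end{equation}
As $q_{n+1}/q_n=(1+O(\eps_{n+1}))\,k_{n+1}/k_n$, the following limit exists:
\begin{equation}\label{eq:varrho}
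 \varrho:=\lim_{n\to\infty}k_n/q_n\in(0,\infty).
\end{equation}

We call a sequence \new{moderate} if it is bounded by $\delta_n^{-o(1)}$. Since $d_n/k_{n-1}=L_{n-1}\to\infty$, every sequence bounded by $\exp O(k_{n-1})$ is moderate. This applies to $k_n$, $q_n$, $1/r_n$, $1/\lambda_n$, $1/\delta_{n-1}$ and $\theta^{-c_n}$. By \eqref{eq:eps} and \eqref{eq:growth}, $1/\gamma_n$ and $1/\gamma_{n+1}$ are moderate too.

\subsection{Model Maps}

Words are written in the alphabet $\{-1,0,1\}$. For $w=w_0\dots w_{k-1}$ let
$$x_w:=\frac12\sum_{i<k}w_i\theta^i,\qquad I(w):=x_w+\theta^k[-1,1],\qquad\hat I(w):=x_w+\theta^k[-5,5].$$
We have $x_{ww'}=x_w+\theta^{k}x_{w'}$ and $|x_w|\leq16/31$. Distinct words of length $k$ have centers more than $14\theta^k$ apart, so their intervals $\hat I(w)$ are disjoint. Moreover,
\begin{equation}\label{eq:prefix}
 \hat I(w)\subset I(w')\quad\text{whenever $w'$ is a proper prefix of $w$.}
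\end{equation}
We define the \new{boxes} and the \new{strips} by
\begin{align*}
 Z_n(w)&:=\lambda_nI(w)\times[-1+2\gamma_n,1-2\gamma_n]&&(|w|=\ell_n),\\
 \Sigma_n(w)&:=\delta_n^2\hat I(w)\times[-\tfrac58,\tfrac58]&&(|w|=k_n).
\end{align*}

Fix $n\geq0$ and drop it from $k,\delta,\zeta,m,c$. We define four smooth area-preserving diffeomorphisms $A,B,\sigma,\kappa$, compactly supported in
$$\Omega_{n+1}:=(-1,1)\times(-1+\gamma_{n+1},1-\gamma_{n+1}).$$
The flow of a Hamiltonian $G$ is given by $\dot x=-\partial_yG$, $\dot y=\partial_xG$. Let $\rho$ be a smooth function equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-\frac58,\frac58)$.

\smallskip\noindent{\bf The shear $A$.} Let $V^s$ be the flow of $\frac12x^2\rho(x/8)\rho(y)$. It is given by $(x,y+sx)$ when $|x|\leq4$ and $|y|,|y+sx|\leq\frac12$. Let $\Xi_w(x,y):=(\delta^2(x_w+\theta^kx),y)$. We set $A:=\Xi_wV^{\zeta\delta}\Xi_w^{-1}$ on each strip $\Sigma_n(w)$, and $A:=\id$ elsewhere.

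\smallskip\noindent{\bf The shear $B$.} This is the time $\delta$ map of $-\frac12y^2\rho(x)\rho(y)$. It equals $(x+\delta y,y)$ on $[-\frac14,\frac14]^2$. We put $\tau:=B\circ A$.

\smallskip\noindent{\bf The offset map $\sigma$.} This is the time $c\log(1/\theta)$ map of $-xy\rho(x)\rho(4y/5)$. On every strip it equals $\diag(\theta^{-c},\theta^c)$.

\smallskip\noindent{\bf The entrance map $\kappa$.} Define a linear map $\Gamma$ by
$$\Gamma(\xi,\eta):=(\delta^2X,\delta Y),\qquad X:=\zeta\xi+\theta^k\eta,\quad Y:=X-\eta.$$
We want
\begin{equation}\label{eq:kappa}
 \kappa(\lambda_{n+1}\xi,y)=\Gamma(\xi,-y)\qquad\text{for }|\xi|\leq1,\ |y|\leq1-2\gamma_{n+1}.
\end{equation}
This linear map is the product
$$\begin{pmatrix}\delta^{1/2}&0\\0&\delta^{-1/2}\end{pmatrix}
\begin{pmatrix}1&0\\1&1\end{pmatrix}
\begin{pmatrix}1&-\theta^k\\0&1\end{pmatrix}
\begin{pmatrix}\delta^{-3/2}&0\\0&\delta^{3/2}\end{pmatrix}.$$
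It is obtained by running successively the flows of $-xy$, $y^2/2$, $x^2/2$ and $xy$, for a total time $O(d_n)$. The trajectories of the points in \eqref{eq:kappa} stay in $\{|x|\leq\frac12,\ |y|\leq1-2\gamma_{n+1}\}$. Multiply the four Hamiltonians by a function equal to $1$ on this set, supported in $\Omega_{n+1}$, and with $C^3$ norm $O(\gamma_{n+1}^{-3})$. The composition of the resulting flows is $\kappa$.

\begin{lemma}\label{lem:slow}
Each of $\kappa^{\pm1}$ and $\sigma^{\pm1}$ is a product of $L_n$ smooth area-preserving diffeomorphisms supported in $\Omega_{n+1}$, whose $C^2$ distance to the identity is at most $\delta_n^{1-o(1)}$. The same bound holds for $B$ and for $\sigma B^{-1}\sigma^{-1}$.
\end{lemma}

\begin{proof}
Hamiltonians with $C^3$ norm at most $Q$, run for a total time $s\leq1/Q$, produce a map within $O(Qs)$ of the identity in $C^2$. For $\kappa$ and $\sigma$, the norms and the total times are moderate, and we cut the time into $L_n=\delta_n^{-1+o(1)}$ equal parts. The maps $\sigma^{\pm1}$ have $C^3$ norm $\exp O(c_n)$. So $\sigma B^{-1}\sigma^{-1}$ is the time $\delta_n$ map of a Hamiltonian with moderate $C^3$ norm.
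\end{proof}

The map $\tau$ has an affine horseshoe that shifts words by $k$ digits.

\begin{lemma}\label{lem:model}
Let $w=w^0\dots w^{m-1}$ with $|w^i|=k$, so that $|w|=\ell_{n+1}$. For $0\leq i\leq m$, the map $\tau^i\kappa$ is affine on $Z_{n+1}(w)$, with linear part
$$\Gamma\begin{pmatrix}1&0\\ \ast&1\end{pmatrix}\begin{pmatrix}\theta^{-ik}/\lambda_{n+1}&0\\0&-\theta^{ik}\end{pmatrix},\qquad|\ast|\leq1.$$
For $i<m$, it sends $Z_{n+1}(w)$ into $\Sigma_n(w^i)$.
\end{lemma}

\begin{proof}
Let $|u|=k$ and $(\xi,\eta)\in I(u)\times[-1,1]$. As $|\zeta-1|\leq2\theta^k$, we have $|X-x_u|\leq4\theta^k$, hence $|X|\leq1$ and $|Y|\leq2$. So $\Gamma(\xi,\eta)\in\Sigma_n(u)$, and both shears act by their affine formulas:
$$Y'=Y+\zeta\theta^{-k}(X-x_u),\qquad X'=X+Y'.$$
Using $\zeta\theta^{-k}=\theta^{-k}-2+\theta^k$, we find $X'=\zeta\theta^{-k}(\xi-x_u)+\theta^kX$. Also $X'-Y'=X$. In other words,
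$$\tau\,\Gamma(\xi,\eta)=\Gamma\left(\theta^{-k}(\xi-x_u),\ \zeta\xi+\theta^k\eta\right).$$
In the coordinates $(\xi,\eta)$, this map sends $I(uu')\times[-1,1]$ into $I(u')\times[-1,1]$ for any word $u'$. Now start from \eqref{eq:kappa} and iterate. The entry $\ast$ equals $\zeta(1-\theta^{2ik})/(\theta^{-k}-\theta^k)$.
\end{proof}

\subsection{Floors, Cells and Conjugacies}

Let $R(x,y):=(x,y+\alpha)$ on $\TT^2$. Put $y_0:=0$ and $y_{n+1}:=y_n-(J_n-1)\alpha_n/2$. The \new{floors} of level $n$ are the disjoint annuli
$$\TT\times\left(y_n+t\alpha+\tfrac{r_n}2(-1,1)\right),\qquad0\leq t<q_n.$$
Replacing $(-1,1)$ by $[-1+\gamma_n,1-\gamma_n]$ gives the \new{core} $F_n(t)$. The rest of the floor is its \new{collar}.

Put $u_0:=r_0/2$ and $u_{n+1}:=\lambda_n\delta_nu_n$. Then $u_n\leq r_n/2$ by \eqref{eq:r}, and $1/u_n$ is moderate. For $b\in\{\pm1\}^n$, define $x^*_b$ by $x^*_\emptyset:=0$ and $x^*_{(b,\pm1)}:=x^*_b\pm\lambda_nu_n/2$. The \new{cells} of level $n$ are the images of $(-1,1)^2$ under the charts
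$$P_{b,t}(x,y):=\left(x_b^*+u_nx,\ y_n+t\alpha+\tfrac{r_n}2y\right),\qquad b\in\{\pm1\}^n,\ 0\leq t<q_n.$$
Observe that $R\circ P_{b,t}=P_{b,t+1}$.

For $0\leq j<J_n$, the times $t=jq_n+t'$ with $0\leq t'<q_n$ form the \new{$j$-th pass} of the tower of level $n+1$ through the tower of level $n$. For such a time,
\begin{equation}\label{eq:transition}
 \iota_j^\pm(x,y):=P_{b,t'}^{-1}P_{(b,\pm1),t}(x,y)=\left(\lambda_n(\pm\tfrac12+\delta_nx),\ \frac{(2j-J_n+1)\alpha_n+r_{n+1}y}{r_n}\right).
\end{equation}
The second coordinate has absolute value at most $J_n/a_n\leq1-2\gamma_n$. So the floor $t$ of level $n+1$ lies in the core $F_n(t')$. The first coordinate shows that the $2^n$ intervals $x_b^*+u_n[-1,1]$ are disjoint.

We now define times $0<s_n<T_n<q_n$ and \new{states} $g_n(t)$, $0\leq t<q_n$. The states are area-preserving diffeomorphisms supported in $\Omega_n$. Let $s_0:=1$, $T_0:=2$ and $g_0(t):=\id$. At level $n+1$, each pass makes three moves, at its times $t'=0,s_n,T_n$, according to the following table. The maps are those with index $n$, and the factors are those of Lemma~\ref{lem:slow}, taken in order.
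$$\begin{array}{l|c|c|c|c}
\text{passes}&t'=0&t'=s_n&t'=T_n&\text{state reached}\\\hline
L_n&\id&\id&\text{a factor of }\kappa&\kappa\\
m_n\text{ forward}&\id&A&B&\tau^{m_n}\kappa\\
L_n&\id&\id&\text{a factor of }\sigma&\sigma\tau^{m_n}\kappa\\
m_n\text{ backward}&\sigma B^{-1}\sigma^{-1}&\sigma A^{-1}\sigma^{-1}&\id&\sigma\kappa\\
2L_n&\id&\id&\text{a factor of }\kappa^{-1}\sigma^{-1}&\id
\end{array}$$
The state $g_{n+1}(t)$ is the composition of all the moves made up to time $t$ included. The forward pass of \new{index} $i$, $0\leq i<m_n$, leads from $\tau^i\kappa$ to $\tau^{i+1}\kappa$. The backward pass of index $i$ leads from $\sigma\tau^{i+1}\kappa$ to $\sigma\tau^i\kappa$. Both are called \new{active}. The \new{turning time} and the final time are
$$s_{n+1}:=(L_n+m_n-1)q_n+T_n,\qquad T_{n+1}:=(J_n-1)q_n+T_n.$$
Thus $g_{n+1}(s_{n+1})=\tau^{m_n}\kappa$, while $g_{n+1}(t)=\id$ for $t=0$ and for $t\geq T_{n+1}$. Note that $T_n/q_n=1-O(\eps_n)$.

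Choose a smooth function $\psi_n$ from $\RR$ onto $[0,1]$, supported in $[1-\frac34\gamma_n,1-\frac14\gamma_n]$, with $C^3$ norm $O(\gamma_n^{-3})$. Define a smooth area-preserving diffeomorphism $h_n$ of $\TT^2$ as follows:
\begin{itemize}
\item on $P_{b,t}(\Omega_n)$ it is $P_{b,t}\,g_n(t)\,P_{b,t}^{-1}$;
\item on the collar of the floor $t$ it is $(x,y)\mapsto\left(x+\psi_n\left(2(y-y_n-t\alpha)/r_n\right),y\right)$;
\item elsewhere it is the identity.
\end{itemize}
Finally, set
$$\Phi_n:=h_0\circ h_1\circ\dots\circ h_n,\qquad f_n:=\Phi_nR\,\Phi_n^{-1}.$$
We have the inclusions
\begin{equation}\label{eq:nest}
 F_{n+1}(0)\subset F_n(0),\qquad F_{n+1}(s_{n+1})\cup F_{n+1}(T_{n+1})\subset F_n(T_n).
\end{equation}
As $h_n$ preserves every core of level $n$, an induction gives
\begin{equation}\label{eq:quiet}
 \Phi_n=\id\ \text{ on }F_n(0)\cup F_n(T_n),\qquad\Phi_n=h_n\ \text{ on }F_n(s_n).
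\end{equation}

\subsection{Words Displayed by a Pass}

The \new{placed strips} of level $n$ are the sets $\iota_j^\pm\Sigma_n(u)$ for the forward passes $j$ and the sets $\iota^\pm_j\sigma\Sigma_n(u)$ for the backward passes $j$, where $|u|=k_n$. Let $W_n$ be their union. By \eqref{eq:transition}, such a set projects to the first axis onto $\lambda_n\hat I(\tilde u)$, where
\begin{equation}\label{eq:display}
 \tilde u=(\pm1)\,0^{3d_n-1}\,u\quad\text{(forward)},\qquad\tilde u=(\pm1)\,0^{3d_n-1-c_n}\,u\quad\text{(backward)}.
\end{equation}
By \eqref{eq:prefix}, it is contained in the box $Z_n(w')$, where $w'$ is the prefix of $\tilde u$ of length $\ell_n$.

\begin{lemma}\label{lem:read}
Let $w=w^0\dots w^{m_n-1}$ with $|w^i|=k_n$, and let $b\in\{\pm1\}^n$. Let $j$ be an active pass of index $i$, and let $t=jq_n+t'$ with $0\leq t'<T_n$. Then
$$\Phi_{n+1}P_{(b,\pm1),t}\left(Z_{n+1}(w)\right)\subset\Phi_nP_{b,t'}\left(W_n\cap Z_n(w')\right),$$
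where $w'$ is the prefix of length $\ell_n$ of the word \eqref{eq:display} with $u=w^i$. This \new{displayed word} $w'$ involves only the first half of $w^i$.
\end{lemma}

\begin{proof}
The state $g_{n+1}(t)$ is $\tau^i\kappa$ or $A\tau^i\kappa$ in a forward pass, and $\sigma A\tau^i\kappa$ or $\sigma\tau^i\kappa$ in a backward pass. Since $A$ preserves each strip, Lemma~\ref{lem:model} shows that it sends $Z_{n+1}(w)$ into $\Sigma_n(w^i)$, respectively $\sigma\Sigma_n(w^i)$. The inclusion now follows from
$$\Phi_{n+1}P_{(b,\pm1),t}=\Phi_nP_{b,t'}\,\iota_j^\pm\,g_{n+1}(t)\quad\text{on }\Omega_{n+1}.$$
The last assertion holds because $\ell_n-3d_n+c_n\leq k_n/2$.
\end{proof}

\section{Analysis of the Limit}\label{sec:limit}

\subsection{Regularity}

Write
$$f_{n+1}=\phi_{n+1}\circ f_n,\qquad\phi_{n+1}:=\Phi_nv_{n+1}\Phi_n^{-1},\qquad v_{n+1}:=h_{n+1}Rh_{n+1}^{-1}R^{-1}.$$
The map $v_{n+1}$ consists of pieces with disjoint supports. In each cell of the floor $t$ it is the move made at time $t$, read in the chart of the cell. The shears of the collars cancel, except for one term that we call the \new{seam}. This is the horizontal shear by
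$$\psi_{n+1}(Y)-\psi_{n+1}(Y-2\alpha_{n+1}/r_{n+1}),\qquad Y:=2(y-y_{n+1})/r_{n+1}.$$
It is supported in the collar of the floor $0$, because $2|\alpha_{n+1}|/r_{n+1}\leq2\delta_{n+1}<\gamma_{n+1}/4$ by \eqref{eq:growth}. In particular,
\begin{equation}\label{eq:supp}
 v_{n+1}\text{ is supported in }F_n(0)\cup F_n(s_n)\cup F_n(T_n).
\end{equation}

The following is the key estimate of the construction.

\begin{lemma}\label{lem:small}
For all large $n$, $\|D\phi_{n+1}-I\|_\infty\leq\delta_n^{1/2}$ and $\|D^2\phi_{n+1}\|_\infty\leq\theta^{-k_n}$.
\end{lemma}

\begin{proof}
Suppose that $g$ is within $\eta$ of the identity in $C^2$, and that $H$ is affine with linear part $\mathsf H$. Then
\begin{equation}\label{eq:conj}
 \|D(HgH^{-1})-I\|\leq\eta\,\|\mathsf H\|\|\mathsf H^{-1}\|,\qquad\|D^2(HgH^{-1})\|\leq\eta\,\|\mathsf H\|\|\mathsf H^{-1}\|^2.
\end{equation}
Say that $H$ has \emph{scale} $s$ if $\|\mathsf H\|/s$ and $s\|\mathsf H^{-1}\|$ are moderate. We examine the three kinds of pieces.

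\emph{The seam.} Here $\Phi_n=\id$ by \eqref{eq:quiet}. The $C^2$ distance to the identity is $O(\delta_{n+1}\gamma_{n+1}^{-3}r_{n+1}^{-2})=\delta_{n+1}^{1-o(1)}\leq\delta_n$.

\emph{The moves at $t'=0$ and $t'=T_n$.} Again $\Phi_n=\id$. The charts of level $n+1$ have scale $\delta_n$, by \eqref{eq:r} and the definition of $u_{n+1}$. Lemma~\ref{lem:slow} and \eqref{eq:conj} give the bounds $\delta_n^{1-o(1)}$ and $\delta_n^{-o(1)}$.

\emph{The moves at $t'=s_n$.} Here $\Phi_n=h_n$. Each piece is supported in a placed strip, hence in a single box $Z_n(w')$. By Lemma~\ref{lem:model} with index $n-1$, the state $g_n(s_n)$ is affine on this box, with linear part $M_n\diag(\theta^{-\ell_n},\theta^{\ell_n})$, where $\|M_n^{\pm1}\|\leq\delta_{n-1}^{-O(1)}$ is moderate. So the corresponding piece of $\phi_{n+1}$ is the conjugate of $V^{\pm\zeta_n\delta_n}$ by the affine map
$$H=P_{b,s_n}\circ g_n(s_n)\circ\iota_j^\pm\circ\sigma^{e}\circ\Xi_u,\qquad e\in\{0,1\}.$$
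The linear part of $\Xi_u$ is $\diag(\delta_n^2\theta^{k_n},1)=\diag(\theta^{2\ell_n},1)$. Its product with $\diag(\theta^{-\ell_n},\theta^{\ell_n})$ is the homothety of ratio $\theta^{\ell_n}$. The linear parts of $\iota_j^\pm$ and $\sigma^e$ are diagonal, with scales $\delta_n$ and $1$, and $P_{b,s_n}$ has scale $1$. Hence $H$ has scale $\delta_n\theta^{\ell_n}$. Now \eqref{eq:conj} with $\eta=O(\delta_n)$ gives the bounds $\delta_n^{1-o(1)}$ and $\delta_n^{-o(1)}\theta^{-\ell_n}\leq\theta^{-k_n}$.
\end{proof}

\begin{proposition}\label{prop:reg}
The sequence $f_n$ converges in the $C^1$ topology to an area-preserving $C^{1,\omega}$ diffeomorphism $f$.
\end{proposition}

\begin{proof}
Each $\phi_{n+1}$ has fixed points, so by Lemma~\ref{lem:small} its $C^1$ distance to the identity is $O(\delta_n^{1/2})$. This is summable. Hence $\|Df_n^{\pm1}\|$ is bounded by some integer $\Lambda$, and $f_n$ converges to an area-preserving $C^1$ diffeomorphism $f$.

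Let $[\,\cdot\,]$ denote the best constant for the modulus $\omega$. By \eqref{eq:eps} and \eqref{eq:growth}, $\beta(\theta^{3k_n})\leq\eps_n/12$, that is, $\omega(\theta^{3k_n})\geq\delta_n^{1/4}$. Consider two points at distance $r$. If $r\geq\theta^{3k_n}$, the values of $D\phi_{n+1}$ at these points differ by at most $2\delta_n^{1/2}\leq2\delta_n^{1/4}\omega(r)$. If $r\leq\theta^{3k_n}$, then $\beta(r)\leq1/3$ and they differ by at most $\theta^{-k_n}r\leq r^{2/3}\leq\theta^{k_n}\omega(r)$. So $[D\phi_{n+1}]\leq2\delta_n^{1/4}$ for large $n$.

Cutting a segment into $\Lambda$ equal parts shows that $[D\phi_{n+1}\circ f_n]\leq\Lambda[D\phi_{n+1}]$. By the chain rule,
$$[Df_{n+1}]\leq(1+\delta_n^{1/2})[Df_n]+2\Lambda^2\delta_n^{1/4}.$$
Each $[Df_n]$ is finite, since $f_n$ is smooth and $\omega(r)\geq r$. So the sequence $[Df_n]$ is bounded, and $[Df]<\infty$.
\end{proof}

We shall study $f$ in the coordinates of level $n$. Define $U_n$ by
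$$\Phi_n^{-1}f\,\Phi_n=U_n\circ R.$$

\begin{lemma}\label{lem:U}
The map $U_n$ is the identity outside the three cores $F_n(0)$, $F_n(s_n)$, $F_n(T_n)$, and it preserves each of them. It equals $ff_n^{-1}$ on $F_n(0)\cup F_n(T_n)$, and it equals $v_{n+1}$ on $F_n(s_n)$.
\end{lemma}

\begin{proof}
We have $\Phi_nU_n\Phi_n^{-1}=ff_n^{-1}=\lim_N\phi_N\circ\dots\circ\phi_{n+1}$. By \eqref{eq:nest}, \eqref{eq:quiet} and \eqref{eq:supp}, each $\phi_N$ with $N\geq n+2$ is supported in $F_n(0)\cup F_n(T_n)$. A homeomorphism supported in disjoint closed annuli preserves each of them. The lemma now follows from \eqref{eq:quiet} and \eqref{eq:supp}.
\end{proof}

In particular, $U_nR$ sends the floor $t$ onto the floor $t+1$ for $0\leq t<q_n-1$. Moreover, every full orbit of $U_nR$ meets the floor $0$. Otherwise it would avoid all the floors, so it would be an orbit of $R$, and these meet every floor.

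\subsection{Minimality}

\begin{proposition}\label{prop:min}
The diffeomorphism $f$ is minimal.
\end{proposition}

\begin{proof}
Let $\mathcal O$ be a full orbit of $f$ and let $N$ be large.

\step1{$\Phi_N^{-1}\mathcal O$ comes within $O(r_{N+1})$ of every point of some circle $\{x_0\}\times\TT$.}

Let $z_t$, $0\leq t<q_{N+1}$, be consecutive points of $\Phi_{N+1}^{-1}\mathcal O$, with $z_0$ in the floor $0$ of level $N+1$. The points $h_{N+1}(z_t)$ belong to $\Phi_N^{-1}\mathcal O$.

If $z_0$ is in the collar, then $z_t=R^tz_0$, and $h_{N+1}$ translates all these points by the same horizontal vector. If $z_0$ is in the core, the sequence departs from an orbit of $R$ only at two times. At time $s_{N+1}$ it may move inside a cell of level $N+2$. At time $T_{N+1}$ it moves by $O(\delta_{N+1}^{1/2})=o(r_{N+1})$. Also, $h_{N+1}$ moves the points of the cores by $O(r_{N+1})$. In both cases the claim follows, because the points $t\alpha$ are $2r_{N+1}$-dense.

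\step2{$\Phi_{N-1}^{-1}\mathcal O$ is $5r_N$-dense in $\TT^2$.}

In each collar of level $N$, the image of $\{x_0\}\times\TT$ under $h_N$ has points with any given first coordinate. Near the support of this shear, $h_N$ has Lipschitz constant $O(\gamma_N^{-3}r_N^{-1})$, which is moderate. So the error $O(r_{N+1})$ of Step~1 becomes $\delta_N^{1-o(1)}=o(r_N)$. The centers of the floors are $2r_N$-dense, and the claim follows.

\step3{Conclusion}

Let $Y_n$ be the set of points $z$ such that, for every $j>n$, $h_j=\id$ on the closed ball of radius $5r_{j+1}$ about $z$. The support of $h_j$ lies in the collars and in $2^j$ vertical annuli of width at most $r_j$. Its $5r_{j+1}$-neighborhood has area $O(\gamma_j+\delta_j+2^jr_j)$, which is summable. Hence the area of $Y_n$ tends to $1$.

Let $z\in Y_n$ and let $N>n$ be large. Step~2 gives a point $z'$ within $5r_N$ of $z$ such that $\Phi_{N-1}(z')\in\mathcal O$. By the definition of $Y_n$, $\Phi_{N-1}(z')=\Phi_n(z')$. Letting $N\to\infty$, we get $\Phi_n(Y_n)\subset\overline{\mathcal O}$. As $\Phi_n$ preserves area, the closed set $\overline{\mathcal O}$ has full area, so it is $\TT^2$.
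\end{proof}

\section{Computation of the Entropy}\label{sec:entropy}

Recall \eqref{eq:varrho} and set
$$h_*:=\frac\varrho4\log3=\lim_{n\to\infty}\frac{\ell_n}{2q_n}\log3>0.$$

\subsection{A Measure for Each Branch}

\begin{proposition}\label{prop:lower}
There are mutually singular $f$-invariant probability measures $\mu_b$, $b\in\{\pm1\}^\NN$, with $h(f,\mu_b)\geq h_*$.
\end{proposition}

\begin{proof}
Write $b|N$ for the first $N$ terms of $b$. Let $\nu_N$ be the uniform probability measure on the points
$$z_w:=\Phi_NP_{b|N,0}(\lambda_Nx_w,0),\qquad|w|=\ell_N.$$
Let $\mu_b$ be an accumulation point of $\bar\nu_N:=\frac1{q_N}\sum_{t<q_N}(f_N^t)_*\nu_N$. It is $f$-invariant because $f_N\to f$ uniformly. Observe that $f_N^tz_w\in\Phi_NP_{b|N,t}(Z_N(w))$.

\step1{Counting the visible digits}

Fix $n$. The compact sets $\Phi_nP_{b|n,0}(Z_n(w'))$ are disjoint. Let $\mathcal P$ be a finite partition with $\mu_b(\partial\mathcal P)=0$, none of whose elements meets two of these sets. Define sets of positions $D_N\subset[0,\ell_N)$, for $N>n$, by
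\begin{align*}
 D_{n+1}&:=\{ik_n+p:\ 0\leq i<m_n,\ 0\leq p<\ell_n-3d_n\},\\
 D_{N+1}&:=\{ik_N+p-3d_N+c:\ 0\leq i<m_N,\ p\in D_N,\ p\geq3d_N,\ c\in\{0,c_N\}\}.
\end{align*}
By \eqref{eq:display}, the digit in position $p\geq3d_N$ of the word displayed by an active pass of index $i$ is the digit of $w$ in position $ik_N+p-3d_N+c$. Here $c=0$ for a forward pass and $c=c_N$ for a backward pass. Applying Lemma~\ref{lem:read} repeatedly, down to level $n$, we see that the $\mathcal P$-itinerary of $z_w$ under $f_N$ during the times $0\leq t<q_N$ determines the digits $w_p$ for all $p\in D_N$.

Since $\ell_{N-1}-3d_{N-1}+c_{N-1}\leq k_{N-1}/2$, every $p\in D_N$ has a residue modulo $k_{N-1}$ smaller than $k_{N-1}/2=c_N$. Hence $D_N$ and $D_N+c_N$ are disjoint. This is the purpose of the offset. It follows that
$$\frac{\#D_{N+1}}{\ell_{N+1}}\geq\frac{2(\#D_N-3d_N)}{k_N}\geq\frac{\#D_N}{\ell_N}-6\eps_N.$$
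As $\#D_{n+1}/\ell_{n+1}=\frac12-2\eps_n$, we obtain
\begin{equation}\label{eq:H}
 H_{\nu_N}\Bigl(\bigvee_{t<q_N}f_N^{-t}\mathcal P\Bigr)\geq\#D_N\log3\geq\Bigl(\frac12-6\sum_{j\geq n}\eps_j\Bigr)\ell_N\log3.
\end{equation}

\step2{Passing to the limit}

Misiurewicz's inequality (see the proof of the variational principle in \cite[Sec.~8.2]{Walters}) states that, for $1\leq p<q_N$,
$$\frac1{q_N}H_{\nu_N}\Bigl(\bigvee_{t<q_N}f_N^{-t}\mathcal P\Bigr)\leq\frac1pH_{\bar\nu_N}\Bigl(\bigvee_{t<p}f_N^{-t}\mathcal P\Bigr)+\frac{2p\log\#\mathcal P}{q_N}.$$
Along the subsequence defining $\mu_b$, the right hand side tends to $\frac1pH_{\mu_b}(\bigvee_{t<p}f^{-t}\mathcal P)$, because $f_N\to f$ uniformly and $\mu_b(\partial\mathcal P)=0$. Use \eqref{eq:H}, and let $p\to\infty$ and then $n\to\infty$. This gives $h(f,\mu_b)\geq h_*$.

\step3{Mutual singularity}

For fixed $n$, the compact sets $K_{b|n}:=\Phi_n\bigl((x^*_{b|n}+u_n[-1,1])\times\TT\bigr)$ are disjoint for distinct $b|n$. During every pass, active or not, $\iota_j^\pm g_{n+1}(t)$ sends $\Omega_{n+1}$ into $\Omega_n$. Therefore
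$$\bar\nu_N(K_{b|n})\geq\prod_{j=n}^{N-1}\frac{J_jq_j}{q_{j+1}}\geq1-O\Bigl(\sum_{j>n}\eps_j\Bigr).$$
The same bound holds for $\mu_b$, since $K_{b|n}$ is closed. If $b\neq b'$, the sets $K_{b|n}$ and $K_{b'|n}$ are disjoint for large $n$, while $\mu_b(K_{b|n})$ and $\mu_{b'}(K_{b'|n})$ tend to $1$. So $\mu_b\perp\mu_{b'}$.
\end{proof}

\subsection{A Zero-One Law}

To bound the entropy from above, we must also control the orbits that miss the strips. Define
$$G_n(t):=\bigcup_{b\in\{\pm1\}^n}\Phi_nP_{b,t}(W_n),\qquad G_n:=\bigcup_{0\leq t<T_n}G_n(t).$$
By Lemma~\ref{lem:U}, $f$ sends $G_n(t)$ onto $G_n(t+1)$ for $t<T_n-1$, preserving $b$ and the placed strip. So these disjoint sets all have the same mass for any invariant measure.

\begin{lemma}\label{lem:01}
If $\mu$ is ergodic and $h(f,\mu)>0$, then $\mu(G_n)\to1$.
\end{lemma}

\begin{proof}
The set $W_{n+1}$ is covered by the boxes of level $n+1$. By Lemma~\ref{lem:read}, $G_{n+1}(jq_n+t')\subset G_n(t')$ when the pass $j$ is active and $t'<T_n$. Hence
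$$\mu(G_{n+1}\setminus G_n)\leq1-\frac{2m_nT_n}{T_{n+1}}=O(\eps_n+\eps_{n+1}).$$
By the Borel--Cantelli lemma, the sequence $1_{G_n}$ is almost everywhere eventually non-increasing. Let $1_G$ be its limit. As $\mu(G_n\triangle fG_n)\leq2/T_n$, the set $G$ is invariant modulo $\mu$. So $\mu(G_n)$ tends to $0$ or to $1$.

Suppose that it tends to $0$. The map $f$ is $C^1$ conjugate to $U_nR$, and $R$ is an isometry. We apply Lemma~\ref{lem:U}. On $F_n(0)\cup F_n(T_n)$, which has mass at most $2/q_n$, the derivative of $U_n$ is bounded independently of $n$. Elsewhere $U_n$ differs from the identity only on $\Phi_n^{-1}G_n(s_n)$. This set is $U_n$-invariant and has mass $\mu(G_n)/T_n$, and on it $\log\|DU_n\|=O(k_n)$. So the top Lyapunov exponent of $\mu$ is at most
$$O(1/q_n)+O\left(\mu(G_n)k_n/T_n\right)\longrightarrow0.$$
By Ruelle's inequality \cite{Ruelle}, which holds for $C^1$ maps, the entropy is at most the sum of the positive exponents. Thus $h(f,\mu)=0$, a contradiction.
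\end{proof}

\subsection{The Upper Bound}

Most of the time, a word of level $n$ determines the position of the orbit.

\begin{lemma}\label{lem:diam}
There are sets $\mathcal T_n\subset\{0,\dots,T_n-1\}$ with $\#\mathcal T_n/T_n\to1$ such that the diameter of $\Phi_nP_{b,t}(Z_n(w))$ tends to zero, uniformly in $b$, $w$ and $t\in\mathcal T_n$.
\end{lemma}

\begin{proof}
Write $m=m_{n-1}$ and $k=k_{n-1}$. Consider an active pass $j$ of the tower of level $n$ whose index lies in $[\sqrt m,m-\sqrt m]$, and the time $t_0:=jq_{n-1}+T_{n-1}$. By \eqref{eq:quiet}, $\Phi_{n-1}=\id$ on the floor $t_0$. So at this time the set in question is $P_{b,t_0}g_n(t_0)(Z_n(w))$. By Lemma~\ref{lem:model}, its diameter is $O(\theta^{(\sqrt m-2)k})$, where we allow a factor $\theta^{-k}$ for the offset map.

The sets at the next $q_{n-1}$ times are its images under the iterates of $f_n$. Their diameters are larger by a factor at most $\Lambda^{q_{n-1}}$, which is $\exp O(k)$ by \eqref{eq:varrho}. So they tend to zero. We have covered $(2m-O(\sqrt m))q_{n-1}=(1-o(1))T_n$ times.
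\end{proof}

\begin{proposition}\label{prop:upper}
Every ergodic measure $\mu$ satisfies $h(f,\mu)\leq h_*$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:01} we may assume that $\mu(G_n)\to1$. Each point of $G_{n+1}(0)$ lies in a unique set $\Phi_{n+1}P_{b,0}(Z_{n+1}(w))$. Partition $G_{n+1}(0)$ according to $b$ and to the first halves of the blocks $w^0,\dots,w^{m_n-1}$. Adding the complement of $G_{n+1}(0)$, we get a partition $\mathcal Q_n$ of $\TT^2$. As $\mu(G_{n+1}(0))\leq1/T_{n+1}$,
$$H_\mu(\mathcal Q_n)\leq o(1)+\frac{(n+1)\log2+\frac12\ell_{n+1}\log3}{T_{n+1}}=h_*+o(1).$$

Let $z\in G_{n+1}(t)$, where $t=jq_n+t'$, the pass $j$ is active and $t'\in\mathcal T_n$. Such points fill a set of measure $1-o(1)$. The past $\mathcal Q_n$-itinerary of $z$ gives the time of its last visit to $G_{n+1}(0)$, hence $t$. It also gives $b$ and the first halves of the blocks. By Lemma~\ref{lem:read}, it therefore determines a set $\Phi_nP_{b|n,t'}(Z_n(w'))$ containing $z$. This set has diameter $o(1)$ by Lemma~\ref{lem:diam}.

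Let $\mathcal P$ be a finite partition with $\mu(\partial\mathcal P)=0$. We have shown that the $\mathcal Q_n$-itinerary of a point determines its element of $\mathcal P$, with a probability of error that tends to zero. Hence
$$h(f,\mu,\mathcal P)\leq H_\mu(\mathcal Q_n)+H_\mu\Bigl(\mathcal P\Bigm|\bigvee_{i\in\ZZ}f^i\mathcal Q_n\Bigr)\leq h_*+o(1).$$
Such partitions $\mathcal P$ exist with arbitrarily small diameter, so $h(f,\mu)\leq h_*$.
\end{proof}

\section{Proof of the Main Results}\label{sec:main}

\subsection{Maximal Entropy Measures}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Propositions~\ref{prop:reg} and~\ref{prop:min} give the regularity of $f$ and assertions (2) and (3). By Propositions~\ref{prop:lower} and~\ref{prop:upper} and the variational principle,
$$h(f,\mu_b)=\htop(f)=h_*>0\qquad\text{for all }b\in\{\pm1\}^\NN.$$
So almost every ergodic component of $\mu_b$ is a maximum measure. If there were only countably many maximum measures, each $\mu_b$ would give positive weight to one of them. Two distinct $\mu_b$ would then share a component, contradicting their mutual singularity.
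\end{proof}

\begin{remark}
The functions $\psi_n$ are used only for minimality. If they are replaced by zero, then $f=R$ outside the annulus $\{|x|\leq u_0\}$. There is still no periodic point, since every orbit crosses $q_n$ disjoint floors for every $n$. Embedding this annulus in the disk by action-angle coordinates, we get an area-preserving $C^{1,\omega}$ diffeomorphism of the disk whose only periodic point is the center. It has positive entropy and uncountably many maximum measures.
\end{remark}

\subsection{The Threshold}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Proposition~\ref{prop:horse} shows that (i) implies (ii).

Assume (ii), and let $f$ be a $C^{1,\omega}$ surface diffeomorphism with positive entropy. By Ruelle's inequality for $f$ and $f^{-1}$, every ergodic measure with positive entropy is hyperbolic. By the variational principle, $f$ has horseshoes with entropy arbitrarily close to $\htop(f)$. Counting their periodic points gives (iii). Hyperbolic sets persist, up to conjugacy, under $C^1$ perturbations \cite[Sec.~18.2]{KH}. This gives (v), which is trivial at maps with zero entropy. Also (iii) implies (iv), since a minimal map of $\TT^2$ has no periodic point.

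Finally, assume that (i) fails. The diffeomorphism of Theorem~\ref{thm:example} contradicts (iv). It is a $C^1$ limit of diffeomorphisms with zero entropy, so it contradicts (v) as well.
\end{proof}

\appendix

\section{Shadowing for Sequences of Maps}

We recall the standard statement used in Sec.~\ref{sec:horse}.

\begin{lemma}\label{lem:shadow}
Given $\lambda<1$ and $K<\infty$, there is $\eta>0$ with the following property. Let $A_i=\diag(A_i^s,A_i^u)$, $i\in\ZZ$, be matrices with fixed block sizes such that $\|A_i^s\|,\|(A^u_i)^{-1}\|\leq\lambda$ and $\|A_i^{\pm1}\|\leq K$. Let $F_i$ be $C^1$ maps from the closed unit ball to $\RR^d$ with $|F_i(0)|\leq\eta$ and $\|DF_i-A_i\|\leq\eta$.

Then there is a unique sequence $(v_i)$ in the unit ball with $F_i(v_i)=v_{i+1}$ for all $i$. The sequence of matrices $DF_i(v_i)$ has a hyperbolic splitting, with constants depending only on $\lambda$ and $K$.
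\end{lemma}

\begin{proof}
The operator $\mathcal L(v)_i:=v_{i+1}-A_iv_i$ is invertible on bounded sequences, with $\|\mathcal L^{-1}\|\leq2/(1-\lambda)$: one sums a geometric series over the past in the stable block and over the future in the unstable block. For small $\eta$, the map $v\mapsto\mathcal L^{-1}\bigl((F_i(v_i)-A_iv_i)_i\bigr)$ is a contraction of the unit ball of this space into itself. Its fixed point is the required sequence.

For small $\eta$, the matrices $DF_i(v_i)$ strictly preserve the cone $\{|v^s|\leq|v^u|\}$ and uniformly expand $|v^u|$ on it. Their inverses do the same for the cone $\{|v^u|\leq|v^s|\}$ and $|v^s|$. The cone criterion \cite[Sec.~6.2]{KH} gives the splitting.
\end{proof}

\end{document}
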